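# Spheres of constant Gaussian curvature in $\mathrm{Sol}_3$ and in homogeneous three-spheres

Claude

*Autonomous unpublished manuscript*

**Abstract:** We extend Liebmann's theorem to $\mathrm{Sol}_3$ and to every homogeneous three-sphere, proving that each positive constant is the Gaussian (extrinsic) curvature of exactly one immersed sphere, up to left translation.

## 1 - Introduction.

Let $M:=M^3$ be a Riemannian manifold and let $\Sigma$ be a connected, immersed surface in $M$ with unit normal $N$ and shape operator $A=\nabla N$. Its **Gaussian**, or extrinsic, **curvature** is $K=\mathrm{Det}(A)$. For $k>0$, we call $\Sigma$ a **$k$-surface** whenever $K=k$, and we then choose $N$ so that $A>0$. A **$k$-sphere** is a $k$-surface diffeomorphic to $S^2$.

Liebmann proved in 1899 that closed $k$-surfaces in $\mathbb R^3$ are round spheres (c.f. [9]), and the same holds in the other simply connected space forms. Like Hopf's theorem on spheres of constant mean curvature, this raises a classification problem in every homogeneous $3$-manifold. For mean curvature, that problem is now solved. After Abresch & Rosenberg [1] had treated product spaces, Daniel & Mira [3] and Meeks [10] treated $\mathrm{Sol}_3$, and Meeks, Mira, Pérez & Ros treated homogeneous three-spheres in [12] and the general case in [11].

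For Gaussian curvature, Espinar, Gálvez & Rosenberg [4] classified $k$-spheres in $\mathbb H^2\times\mathbb R$ and $\mathbb S^2\times\mathbb R$, and Gálvez & Mira [6] did so whenever the isometry group is $4$-dimensional. In all these spaces, rotational symmetry reduces the construction of a model sphere to an ODE. To our knowledge, the problem has remained open in every homogeneous space without rotations. We solve it for $\mathrm{Sol}_3$, the one remaining Thurston geometry, and for all homogeneous three-spheres.

Recall that $\mathrm{Sol}_3$ is $\mathbb R^3$ with the following product and left invariant metric:
$$(x,y,z)(x',y',z')=(x+e^{-z}x',\,y+e^zy',\,z+z'),\qquad e^{2z}dx^2+e^{-2z}dy^2+dz^2.$$

**Theorem 1.1**

*For every $k>0$, there exists an embedded $k$-sphere $S_k$ in $\mathrm{Sol}_3$ such that:*

*(i) $S_k$ is invariant under $x\mapsto-x$, $y\mapsto-y$ and $(x,y,z)\mapsto(y,x,-z)$; and*

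*(ii) every closed, immersed $k$-surface in $\mathrm{Sol}_3$ is a left translate of $S_k$.*

Every homogeneous three-sphere is isometric to $\mathrm{SU}(2)$ with a left invariant metric (c.f. [12]). Its sectional curvatures may take both signs.

**Theorem 1.2**

*Furnish $\mathrm{SU}(2)$ with any left invariant metric. For every $k>0$, there exists a $k$-sphere $S_k$ such that:*

*(i) $S_k$ bounds an immersed ball; and*

*(ii) every immersed $k$-sphere, and every closed, embedded $k$-surface, is a left translate of $S_k$.*

*Remark:* We make no claim about the other Lie groups with $3$-dimensional isometry group.

Our curvature bounds adapt an estimate developed by Smith [16] for the Plateau problem. The equation is studied intrinsically, using the operator $A^{ij}\nabla_i\nabla_j$ and convex functions on $M$, and the resulting compactness allows a rigid, locally rigid solution to be continued. As in [3], we continue spheres whose Gauss map is a diffeomorphism, and, as in [11] and [12], any degeneration produces a surface invariant under a Killing field.

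The Morse index and flux arguments used for mean curvature rely on a variational structure that we do not have here. In $\mathrm{SU}(2)$, we use convexity and the second variation of length instead. In $\mathrm{Sol}_3$, the main difficulty is to exclude long necks. We show that the cylinder modelling such a neck has an additional symmetry, and that this makes the linear equation satisfied by the Jacobian of the Gauss map unstable.

The argument is arranged in the following way:

(a) in Sections 2 and 3, we describe limits of convex balls and obtain curvature bounds;

(b) in Section 4, we recall why spheres with invertible Gauss map are rigid;

(c) in Section 5, we prove compactness in $\mathrm{SU}(2)$;

(d) in Sections 6, 7 and 8, we prove compactness in $\mathrm{Sol}_3$; and

(e) in Section 9, we deduce both theorems.

## 2 - Limits of Convex Balls.

Let $M$ be one of the above groups, with identity $e$. A **convex domain** is a complete, connected Riemannian $3$-manifold $B$ with boundary, together with a local isometry into $M$, such that $A>0$ for the exterior normal. It is a **convex ball** if it is diffeomorphic to a closed ball.

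Shortest paths in $B$ are geodesics. Thus, fixing $r_0\leqslant1$ much smaller than the convexity radius of $M$, the closed ball of radius $r_0$ about any $p\in B$ is sent isometrically onto a convex subset of $M$. Let $\mathrm{vol}(p)$ be its volume. The Bishop-Gromov inequality likewise holds in $B$, so that:
$$d_B(p,q)\leqslant R\ \Rightarrow\ \mathrm{vol}(p)\leqslant C(M,R)\,\mathrm{vol}(q).\tag{1}$$

Throughout the sequel, $(B_j)$ denotes a sequence of convex balls whose boundaries $\Sigma_j$ are $k_j$-spheres, where $k_j\to k\in\,]0,\infty[$. We call it **non-collapsing** if $\mathrm{vol}$ has a positive lower bound independent of $j$. Given $p_j\in B_j$, let $\Omega_j$ be the ball of radius $r_0$ in $B_j$ about $p_j$, left translated so that $p_j=e$. A **local limit** is any Hausdorff limit $\Omega$ of a subsequence of $(\Omega_j)$.

**Proposition 2.1**

*Every local limit either has non-empty interior or is a diameter of the ball of radius $r_0$ about $e$.*

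**Proof:** $\Omega$ is convex and is therefore a totally geodesic submanifold with possibly non-smooth boundary (c.f. [2]).

Suppose that it has dimension $2$. Take Fermi coordinates over a small disc in its relative interior. Limits of normals to $\Sigma_j$ support $\Omega$, so the normals over this disc become vertical. $\Sigma_j$ thus contains the graph of a function $g_j$, tending to $0$ in the $C^1$ sense, with $\Omega_j$ lying locally above it. For any $\epsilon>0$ and large $j$, $g_j-\epsilon|x|^2$ has an interior maximum. There $0<A\leqslant3\epsilon$, which is absurd for small $\epsilon$.

Suppose now that $\Omega$ is contained in a geodesic $\gamma$ and has an end point $q$ in the open ball. This includes the case $\Omega=\{q\}$. Let $r$ be the distance to $\gamma$ and let $t$ be the Fermi coordinate along $\gamma$, with $t(q)=0$ and $t\leqslant0$ over $\Omega$. Near $q$, the function $\varphi=t+d(\cdot,q)^2$ is strictly convex, and:
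$$\mathrm{Hess}(r)=r^{-1}\tau\otimes\tau+O(r),$$
where $\tau$ is the unit angular covector.

The restriction of $\varphi+r$ to $\Omega$ has a strict local maximum at $q$. Its restriction to $\Omega_j$ therefore has a local maximum at some $q_j\to q$, which must lie on $\Sigma_j$. Since $\Sigma_j$ is smooth, whilst the sublevel sets of $\varphi+r$ are conical along $\gamma$, we have $r(q_j)>0$. At $q_j$, $\|\nabla(\varphi+r)\|\to\sqrt2$ and $\tau(N)\to0$. Comparing second fundamental forms yields $k_j\geqslant1/(Cr(q_j))\to\infty$, which is absurd. $\square$

## 3 - Second Order Bounds.

Let $(B_j)$ be as above. The aim of this section is:

**Proposition 3.1**

*If $(B_j)$ is non-collapsing, then the shape operators of $(\Sigma_j)$ are uniformly bounded, as are their covariant derivatives of each order. Moreover, $\Sigma_j$ has a normal collar of uniform width in $B_j$.*

*Remark:* This can also be approached through Labourie's theory of pseudo-holomorphic curves [8]. We give a direct proof based on Proposition 6.6 of [16]. In dimension $2$, the calculation made there leaves a positive gradient term. We exploit it by a doubling argument of the kind used for the $\sigma_2$ equation by Qiu [14] and Shankar & Yuan [15].

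Let $\lambda_1\geqslant\lambda_2$ be the eigenvalues of $A$ over a $k$-surface, let $A^{ij}$ be the inverse of $A$, and denote:
$$\Delta f=A^{ij}f_{;ij},\qquad\|\nabla f\|_A^2=A^{ij}f_{;i}f_{;j}.$$

**Lemma 3.2**

*Wherever $\lambda_1\geqslant1+2\sqrt k$, the following hold with locally uniform constants:*

*(i) $\Delta\log\lambda_1\geqslant\frac12\|\nabla\log\lambda_1\|_A^2-C\lambda_1$;*

*(ii) $\Delta\varphi\geqslant\lambda_1/C-C$, for any fixed strictly convex function $\varphi$ on an open subset of $M$; and*

*(iii) $|\Delta\Psi|\leqslant C\lambda_1$, for any fixed smooth function $\Psi$ of position and normal.*

**Proof:** Observe that $1/\lambda_2=\lambda_1/k$. Differentiating $\log\mathrm{Det}(A)=\log k$ gives, in a principal frame:
$$\sum_i\frac{A_{ii;m}}{\lambda_i}=0,\qquad\sum_i\frac{A_{ii;11}}{\lambda_i}=\sum_{i,m}\frac{A_{im;1}^2}{\lambda_i\lambda_m}=\frac{2A_{11;1}^2}{\lambda_1^2}+\frac{2A_{12;1}^2}{\lambda_1\lambda_2}.$$
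By the Codazzi equation, $\nabla A$ is symmetric up to components of the curvature tensor of $M$. These are $O(1)$, with derivatives $O(\lambda_1)$. By the Gauss equation, the intrinsic curvature is bounded. Hence $A_{11;ii}=A_{ii;11}+O(\lambda_1)$. Since $\lambda_{1;i}=A_{11;i}$ and $\lambda_{1;ii}\geqslant A_{11;ii}$:
$$\Delta\log\lambda_1\geqslant\frac{2A_{11;1}^2}{\lambda_1^3}+\frac{2A_{12;1}^2}{\lambda_1^2\lambda_2}-\|\nabla\log\lambda_1\|_A^2-C\lambda_1.$$
As $2A_{12;1}^2\geqslant\frac32A_{11;2}^2-C$, (i) follows.

Assertion (ii) follows from $\Delta\varphi=A^{ij}\mathrm{Hess}^M(\varphi)_{ij}-2d\varphi(N)$.

Finally, let $f$ be a coordinate function or a component of $N$ in a smooth frame. Then $\|\nabla f\|_A^2$ and $\Delta f$ are $O(\lambda_1)$, since the only third order term is $\sum_iA_{im;i}/\lambda_i=O(1/\lambda_2)$. The chain rule yields (iii). $\square$

**Proof of Proposition 3.1:** Suppose that $\Lambda_j:=\max_{\Sigma_j}\lambda_1\to\infty$, and take a local limit $\Omega$ at points where this maximum is attained. Choose normal coordinates about $e$ whose third axis points into the interior of $\Omega$. By convexity, near $e$, $\Omega_j$ is the region above the graph of a function $g_j$, and these functions are uniformly Lipschitz. Over the disc $|x|\leqslant2r$:
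$$D^2g_j=\mathcal A+O(r),\tag{2}$$
where $\mathcal A$ is the matrix of the second fundamental form, multiplied by a factor lying between positive constants. We fix $r$ small.

*Step 1.* The limit $g$ of $(g_j)$ is semiconvex and thus twice differentiable almost everywhere. Let $x_0$ be such a point and let $A_0$ be the second fundamental form of the graph there. For $\epsilon>0$, choose a smooth interior tangent at $x_0$ with second fundamental form $A_0+\epsilon$. For large $j$, a vertical translate of it is an interior tangent to $\Sigma_j$ at a nearby point, where consequently $0<A\leqslant A_0+2\epsilon$. It follows that $A_0\geqslant0$ and $\mathrm{Det}(A_0)\geqslant k$.

There therefore exists a strictly convex function $\varphi$ whose restriction to the graph of $g$ has a strict local maximum, equal to $0$, at $x_0$. Choose $\delta>0$ and discs $U'\subset U$ about $x_0$ such that, on $\Sigma_j$ for large $j$, $\varphi\leqslant-2\delta$ over $\partial U$ and $\varphi\geqslant-\delta$ over $U'$. By Lemma 3.2 (i) and (ii), for every large $m$, $\lambda_1$ is bounded at any interior maximum of $\log\lambda_1+m\varphi$. Thus $\sup_{U'}\lambda_1\leqslant C_m+e^{-m\delta}\Lambda_j$. Since $m$ is arbitrary:
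$$\sup\nolimits_{U'}\lambda_1=o(\Lambda_j).\tag{3}$$

*Step 2.* Denote $\xi=x-x_0$ and, for $|\xi|\leqslant r$, define:
$$\Psi=-\tfrac12|\xi|^2-\big(\xi\cdot Dg_j(x)-g_j(x)+g_j(x_0)\big).$$
By (2), $\Psi\leqslant-|\xi|^2/4$. Choosing $x_0$ close enough to $0$, we may suppose that $\Psi(0)\geqslant-r^2/8$.

The eigenvalues $\mu_i$ of $\mathcal A$ are comparable to $\lambda_i$ and, in a basis of eigenvectors, $D_i\Psi=-(1+\mu_i)\xi_i+O(r|\xi|)$. Both of the numbers $(1+\mu_i)^2/\mu_i$ are at least $\lambda_1/C$, and so:
$$\|\nabla\Psi\|_A^2\geqslant\lambda_1|\xi|^2/C.$$
At an interior maximum of $\log\lambda_1+m\Psi$ where Lemma 3.2 applies, we therefore have:
$$0\geqslant\big(m^2|\xi|^2/2C-C(1+m)\big)\lambda_1.$$
Fix $m$ so large that this is impossible outside $U'$. The maximum is then attained where $\lambda_1$ is bounded, or in $U'$, or where $|\xi|=r$. By (3):
$$\Lambda_je^{-mr^2/8}\leqslant\max\big(C,\ o(\Lambda_j),\ \Lambda_je^{-mr^2/4}\big),$$
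which is absurd.

Thus $A$ is bounded and the equation is uniformly elliptic. Higher order bounds follow from the Evans-Krylov and Schauder estimates (c.f. [7]). Near any sequence of boundary points, $B_j$ is then the region above a smoothly subconvergent sequence of graphs, and this yields the collar. $\square$

## 4 - Rigidity and the Gauss Map.

Let $\Sigma$ be a $k$-surface in $M$. By elliptic regularity, it is real analytic. Its **Gauss map** $G:\Sigma\to S^2\subset T_eM$ is the left translate of $N$ to the identity. We denote its Jacobian by $J$. Over a sphere, $G$ has degree $1$, and is thus a diffeomorphism exactly when $J>0$.

A variation of $\Sigma$ with normal component $u$ changes $\log K$ by $-Lu$, where:
$$L=\Delta+\mathrm{Tr}\big(A+A^{-1}R(\cdot,N)N\big).$$
Every right invariant vector field $V$ is a Killing field, so that $u_V:=\langle V,N\rangle$ satisfies $Lu_V=0$. Suppose that $V$ and a left invariant field $E$ are both tangent to $\Sigma$ at $p$. Since $[V,E]=0$, at this point:
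$$du_V(E)=\langle AV,E\rangle+\langle\nabla_VE,N\rangle=\langle dG(V),E\rangle.\tag{4}$$
In particular, $J(p)=0$ if and only if the $1$-jet of $u_V$ vanishes at $p$ for some $V\neq0$.

The first part of the next result is a special case of [5]. We recall its proof, which also yields the second part.

**Proposition 4.1**

*Let $S$ be a $k$-sphere with $J>0$. Then:*

*(i) every $k$-sphere in $M$ is a left translate of $S$; and*

*(ii) every solution of $Lu=0$ over $S$ equals $u_V$ for a unique right invariant field $V$.*

**Proof:** (i). Let $\Sigma$ be a $k$-sphere. For $p\in\Sigma$, exactly one point of $S$ has the same Gauss image as $p$. Let $S_p$ be the left translate of $S$ carrying this point to $p$, and let $Q(p)$ be the difference of the two second fundamental forms there. These are positive with equal determinants, so $Q(p)$ is either indefinite or zero.

Suppose that $Q(p)=0$ but that $\Sigma\neq S_p$ near $p$. The difference of their graph functions solves a linear elliptic equation. In suitable coordinates, its leading term is therefore a harmonic polynomial of degree $m\geqslant3$, and $Q$ is a non-zero multiple of the Hessian of this polynomial, up to $O(|x|^{m-1})$. Thus $p$ is an isolated zero, about which the positive eigendirection of $Q$ has index $1-m/2<0$.

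By the Poincaré-Hopf Theorem, $\Sigma$ must therefore coincide with $S_p$ near some $p$. By analyticity, $p\mapsto S_p$ is then constant.

(ii). For each $p$, there is a unique $V$ such that $u-u_V$ has vanishing $1$-jet at $p$. Let $Q(p)$ be the Hessian of this difference at $p$, and argue as before. $\square$

**Proposition 4.2**

*Let $Z$ be a complete, connected, smooth pointed limit of $k_j$-surfaces with $J>0$. If $J$ vanishes at a point $p$ of $Z$, then some non-zero right invariant field is everywhere tangent to $Z$.*

**Proof:** Choose $V\neq0$ such that the $1$-jet of $u_V$ vanishes at $p$, and $V'$ such that $u_{V'}(p)>0$. If $u_V$ is not identically zero, its leading term is a harmonic polynomial of degree at least $2$. Then $u_V/u_{V'}$ has an isolated critical point of negative index. The same quotient thus has a critical point over nearby surfaces. If $t$ is the critical value, the $1$-jet of $u_{V-tV'}$ vanishes there, which contradicts $J>0$. $\square$

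We now fix a finite group $\mathsf F$ of isometric automorphisms of $M$ which leaves no non-zero vector of $T_eM$ invariant. For $\mathrm{Sol}_3$, it is generated by the three maps in Theorem 1.1. For $\mathrm{SU}(2)$, there is an orthonormal basis of the Lie algebra in which the bracket of any two vectors is a multiple of the third (c.f. [13]), and $\mathsf F$ is generated by the maps changing the signs of two of these vectors.

**Definition 4.3**

*A **model** is a $k$-sphere which bounds a convex ball, satisfies $J>0$, and whose parametrisation by $G^{-1}$ is $\mathsf F$-equivariant.*

In Sections 5 to 8, we suppose that every $\Sigma_j$ is a model.

## 5 - Compactness in Homogeneous Three-Spheres.

Let $M$ be $\mathrm{SU}(2)$ with a left invariant metric. We show:

**Proposition 5.1**

*$(B_j)$ is non-collapsing, and $J$ has a positive lower bound over $\Sigma_j$ independent of $j$.*

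**Lemma 5.2**

*The diameter of any convex domain is bounded in terms of $M$ only.*

**Proof:** Let $\gamma:[0,T]\to M$ be a unit speed geodesic. For right invariant $V$, $\langle V,\dot\gamma\rangle$ is constant. Let $(V,W)$ be a basis of the plane on which this constant vanishes, orthonormal for a fixed bi-invariant metric. Both are uniformly bounded Jacobi fields along $\gamma$, and, by the Killing equation:
$$\omega:=\langle V,W'\rangle-\langle V',W\rangle=-\langle[V,W],\dot\gamma\rangle.$$
Since $\mathfrak{su}(2)$ has no $2$-dimensional subalgebra, $\omega\neq0$. By compactness, $|\omega|$ is bounded below independently of $\gamma$.

If $f$ and $g$ vanish at $0$ and $T$, the index form of $fV+gW$ is:
$$\int_0^T\|f'V+g'W\|^2dt+\omega\int_0^T(f'g-fg')\,dt.$$
Let $(f,g)$ run at constant speed once around a unit circle through the origin. With the appropriate orientation, this quantity is at most $C/T-2\pi|\omega|$. A shortest path between interior points of a convex domain stays in the interior and has non-negative index form. Its length is therefore bounded. $\square$

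**Proof of Proposition 5.1:** Suppose that $(B_j)$ collapses. By (1) and Lemma 5.2, along a subsequence, $\mathrm{vol}\to0$ uniformly. By Proposition 2.1, all local limits of this subsequence are diameters.

For $p\in\Sigma_j$, let $E(p)$ be the set of unit vectors whose geodesics remain in $B_j$ up to time $r_0/2$. For large $j$, and uniformly in $p$, $E(p)$ is Hausdorff close to a pair of antipodal vectors $\pm v$. Every element of $E(p)$ points into $B_j$, so $v$ is almost tangent to $\Sigma_j$. Since $E$ is upper semicontinuous, we may patch the forms $v\otimes v$ together by a partition of unity, obtaining a continuous field of forms which is everywhere close to $v\otimes v$. Its principal eigendirection projects to a line field over $\Sigma_j$. This is absurd, since $\Sigma_j$ is a sphere.

Proposition 3.1 now applies. By Lemma 5.2 and the Bishop-Gromov inequality, the volume of $B_j$ is bounded. The uniform collar then bounds the area of $\Sigma_j$, so that $(\Sigma_j)$ subconverges smoothly to an immersed sphere. Non-zero right invariant fields never vanish and cannot be everywhere tangent to a sphere. By Proposition 4.2, $J>0$ over every such limit, and the result follows. $\square$

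## 6 - Horizontal Control in $\mathrm{Sol}_3$.

Let $M$ be $\mathrm{Sol}_3$. Consider the left invariant orthonormal frame $E_1=e^{-z}\partial_x$, $E_2=e^z\partial_y$, $E_3=\partial_z$, with dual frame $(\theta_i)$, and denote $N_i=\theta_i(N)$. The right invariant fields are spanned by $\partial_x$, $\partial_y$ and:
$$V_0=-XE_1+YE_2+E_3,\qquad\text{where }X=e^zx,\quad Y=e^{-z}y.$$
In the coordinates $(X,Y,z)$, the flow of $V_0$ is translation in $z$ and the volume form is $dXdYdz$. We compute:
$$\begin{gathered}\mathrm{Hess}(z)=\theta_1^2-\theta_2^2,\\ \mathrm{Hess}(X)=X(\theta_1^2-\theta_2^2+\theta_3^2),\qquad\mathrm{Hess}(Y)=Y(\theta_2^2-\theta_1^2+\theta_3^2).\end{gathered}\tag{5}$$
The level sets of $x$ and of $y$ are totally geodesic hyperbolic planes. We will establish:

**Proposition 6.1**

*(i) Over $\Sigma_j$, $N_1$ has the sign of $X$ and $N_2$ has the sign of $Y$;*

*(ii) $X$ and $Y$ are bounded over $B_j$, independently of $j$; and*

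*(iii) $(B_j)$ is non-collapsing.*

We start with the usual slicing argument of Hadamard type (c.f. [4]).

**Lemma 6.2**

*Every closed, immersed surface in $\mathrm{Sol}_3$ with $K>0$ is an embedded sphere. Its intersections with the level sets of $x$ and $y$ bound convex subsets of these planes.*

**Proof:** At a critical point of $x$ on the surface, its Hessian is a non-zero multiple of $A$. Thus $x$ is a Morse function with no saddles, so the surface is a sphere and there are exactly two critical points. Every intermediate level is a single, locally strictly convex, closed curve in a hyperbolic plane. In the Klein model, its rotation index is $1$ near the extrema, and hence at every level. All these curves are therefore embedded and convex. The same applies to $y$. $\square$

**Proof of Proposition 6.1:** We suppress $j$ and view $B$ as the region bounded by $\Sigma$.

(i). By equivariance and injectivity, $N_1$ vanishes exactly at the fixed points of $x\mapsto-x$. It is positive where $x$ is greatest, and so has the sign of $x$. Likewise for $N_2$.

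In particular, $B$ is preserved upon reducing $|x|$ or $|y|$. Let $[-\ell,\ell]$ be the range of $z$ over $B$, and let $a(z)$ be the greatest value of $X$ at height $z$. It is attained in $P:=B\cap\{y=0\}$.

With $t=e^{-z}$, the coordinates $(x,t)$ identify $\{y=0\}$ with the upper half plane. By Lemma 6.2, $P$ is hyperbolically convex. It is also convex in the Euclidean sense, since $G$ restricts to the Euclidean Gauss map of $\partial P$. Its half-width $ta$ is thus a concave function of $t\in[e^{-\ell},e^\ell]$, and so:
$$z_1\leqslant z_2\ \Rightarrow\ a(z_2)\geqslant(1-e^{z_2-\ell})\,a(z_1).\tag{6}$$

(ii). By [10], $\mathrm{Sol}_3$ contains a sphere of constant mean curvature $H$ for every $H>0$. Fix one, $T$, with $H^2<\inf_jk_j$, contained in $\{z<0\}$.

Suppose that $a$ takes the value $R$. After flowing along $V_0$, this happens at $t=1$. By hyperbolic convexity, $P$ then contains $\{t\geqslant1,\ x^2+t^2\leqslant1+R^2\}$. For large $R$, the interior of this set contains the projection of $T$ along $\partial_y$. By (i), $\Sigma\cap\{y>0\}$ is a graph over the interior of $P$. Some translate of $T$ along $\partial_y$ is therefore an interior tangent to this graph. At the point of contact, $H^2\geqslant k_j$, which is absurd. This bounds $X$ and, by symmetry, $Y$.

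(iii). Let $\Omega$ be a local limit at the lowest point $(0,0,-\ell)$. It lies in $\{z\geqslant0\}$, is invariant under both reflections, and contains the projection onto the $z$-axis of each of its points near $e$. If it were a diameter, it would thus be tangent to $E_1$ or $E_2$ and would lie in $\{z=0\}$ near $e$, contradicting (5).

By Proposition 2.1, $\mathrm{vol}$ is therefore bounded below at the lowest point. Since $Y$ is bounded, $a(z_1)\geqslant1/C$ for some $z_1\leqslant1-\ell$. By (6), $a$ is bounded below for $|z|\leqslant\ell-1$. A local limit at points of the axis in this range contains both a vertical and a horizontal segment, so that $\mathrm{vol}$ is bounded below there too. By (ii), every point of $B$ lies at bounded distance in $B$ from such a point or from the lowest point. We conclude by (1). $\square$

## 7 - Invariant Cylinders.

Let $Z$ be a complete, connected $k$-surface in $\mathrm{Sol}_3$ which is invariant under $V_0$. Suppose that, over $Z$, $X$ and $Y$ are bounded and $XN_1,YN_2\geqslant0$. In the coordinates $(X,Y,z)$, $Z=\Gamma\times\mathbb R$ for some complete, immersed plane curve $\Gamma$, which we parametrise by Euclidean arc length $\sigma$. The operator $L$ preserves functions of $\sigma$. We will prove:

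**Proposition 7.1**

*(i) $\Gamma$ is closed, and is symmetric about both axes and about the diagonal $X=Y$;*

*(ii) $N_1N_2$ vanishes only where $\Gamma$ meets the axes, and these zeros are simple; and*

*(iii) let $[0,\sigma_*]$ be the arc of $\Gamma$ from the positive $X$-axis to the diagonal. If $f(\sigma)$ solves $Lf=0$ with $f(\sigma_*)=0$ and $f'(\sigma_*)=-1$, then $f'(0)<0$.*

Let $(c,s)=(\cos\alpha,\sin\alpha)$ be the Euclidean normal to $\Gamma$ on the side of $N$, and orient $\Gamma$ so that its tangent is $(-s,c)$. Denote:
$$\kappa=\alpha',\qquad h=cX+sY,\qquad w=cX-sY.$$
Then $N=(cE_1+sE_2+wE_3)/\sqrt{1+w^2}$. The tangent vectors $-sE_1+cE_2$ and $V_0$ have Gram determinant $1+w^2$. By (5), the second fundamental form in this basis is:
$$\frac1{\sqrt{1+w^2}}\begin{pmatrix}\kappa-w\cos2\alpha&w(sX-cY)\\w(sX-cY)&h+w(X^2-Y^2)\end{pmatrix}.$$
Since $w^2=(X^2-Y^2)\cos2\alpha+(sX-cY)^2$, the curvature of any $V_0$-invariant surface satisfies:
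$$K(1+w^2)^2=\kappa\big(h+w(X^2-Y^2)\big)-wh\cos2\alpha-w^4.\tag{7}$$
Over $Z$, convexity gives:
$$\kappa>w\cos2\alpha,\qquad h+w(X^2-Y^2)>0.\tag{8}$$
In particular, $K=k$ is a regular second order ODE for $\Gamma$.

**Lemma 7.2**

*$\Gamma$ is closed and symmetric about both axes. It meets the open first quadrant in a single arc, along which $c,s>0$. Along this arc, $w$ vanishes exactly once, and $\alpha$ takes the value $\pi/4$ exactly once.*

**Proof:** Since $Z$ is not totally geodesic, we may suppose, after a reflection, that $\Gamma$ meets the open first quadrant. There $u_{\partial_x}=e^zN_1\geqslant0$. If it vanished somewhere, it would vanish identically, by the strong maximum principle and analyticity. $Z$ would then be invariant under $\partial_x$, and $X$ would be unbounded. Thus $c>0$, and likewise $s>0$.

The arc is therefore monotone and bounded, and so joins the two positive half-axes. It is not tangent to the $X$-axis, since at such a point $N=E_2$ and, by convexity, $Z$ would lie locally in $\{y\leqslant0\}$. It thus crosses this axis and, as $YN_2\geqslant0$, does so orthogonally. The same holds for the $Y$-axis. The first two assertions follow by uniqueness for the ODE.

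By (8), $\kappa>0$ wherever $w=0$ or $\alpha=\pi/4$. Since $w'=-\kappa(sX+cY)-2cs$, each of these values can only be crossed in one direction, and the last assertion follows. $\square$

Let $(X_*,Y_*)$ be the zero of $w$ and let $\Gamma_1$ be the arc joining the $X$-axis to this point. Exchanging $X$ and $Y$ if necessary, we suppose that $\alpha\leqslant\pi/4$ there. Away from this end point, along $\Gamma_1$:
$$w>0,\qquad c>s,\qquad\kappa>0.$$
Let $\Gamma_1^\lambda$ be the image of $\Gamma_1$ under $(X,Y)\mapsto(\lambda X,Y/\lambda)$, and let $K_\lambda$ be the curvature of the corresponding surface. Denoting $n^2=\lambda^{-2}c^2+\lambda^2s^2$, this map replaces $(w,h,\kappa)$ with $(w/n,h/n,\kappa/n^3)$. By (7):
$$K_\lambda(n^2+w^2)^2=\kappa\big(h+w(\lambda^2X^2-\lambda^{-2}Y^2)\big)+wh(\lambda^2s^2-\lambda^{-2}c^2)-w^4.$$
Away from the end point, the right hand side has positive derivative in $\lambda$. Moreover, $n^2-1=(\lambda^2-1)(s^2-\lambda^{-2}c^2)$. Hence, at all such points:
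$$\partial_\lambda K_\lambda|_{\lambda=1}>0,\qquad\text{and}\qquad1<\lambda\leqslant\cot\alpha\ \Rightarrow\ K_\lambda>k.\tag{9}$$

The next proof is a variant of Alexandrov reflection, in which the reflections are not isometries.

**Lemma 7.3**

*$\Gamma$ is symmetric about the diagonal.*

**Proof:** At $(X_*,Y_*)$, $\cot\alpha=Y_*/X_*$. If this equals $1$, then $\Gamma$ meets the diagonal orthogonally and we are done. Suppose that $Y_*/X_*>1$.

Let $\Gamma_2$ be the reflection in the diagonal of the remaining part of the arc in the first quadrant. It solves the same ODE and joins the $X$-axis to $(Y_*,X_*)$. The function $\Pi=XY$ satisfies $\Pi'=w$, so both arcs are parametrised by $\Pi\in[0,\Pi_*]$. Denote their abscissae and angles by $X_i(\Pi)$ and $\alpha_i(\Pi)$.

By (8), $d\alpha_i/d\Pi>\cos2\alpha_i$. The function $\beta=\alpha_1+\alpha_2-\pi/2$ therefore satisfies:
$$d\beta/d\Pi>-2\sin(\beta)\cos(\alpha_1-\alpha_2)\geqslant-2|\beta|.$$
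If $\beta$ were positive somewhere, it would remain positive up to and including $\Pi_*$, where it vanishes. Thus $\beta\leqslant0$, that is:
$$\cot\alpha_1\cot\alpha_2\geqslant1.\tag{10}$$

Define $\lambda=\max(X_2/X_1)\geqslant Y_*/X_*>1$. The arc $\Gamma_1^\lambda$ lies on the exterior side of $\Gamma_2$ and touches it.

Suppose that they touch where $\Pi<\Pi_*$. They are tangent there, and $\lambda\leqslant\cot\alpha_1$. Indeed, this is trivial if $\Pi=0$, and otherwise follows from (10), since $\cot\alpha_2=\lambda^{-2}\cot\alpha_1$. By (9), $K_\lambda>k$. However, the exterior curve has the smaller Euclidean curvature, so that, by (7) and (8), $K_\lambda\leqslant k$. This is absurd.

They therefore touch only at $\Pi_*$, where they are tangent, and $\lambda=Y_*/X_*$. Since $\alpha_1$ is increasing, $\lambda\leqslant\cot\alpha_1$ throughout $\Gamma_1$, and so $K_\lambda\geqslant k$. Write both arcs near their common end point as graphs over the $Y$-axis. Their difference $d$ is positive except at this end point, where $d=d'=0$. By (7) and (8), it satisfies $d''\leqslant C(d+|d'|)$. This contradicts Hopf's boundary point lemma. $\square$

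**Proof of Proposition 7.1:** Assertions (i) and (ii) follow from Lemmas 7.2 and 7.3, since, by (8), $\kappa>0$ on the axes. Moreover, $\Gamma_1=[0,\sigma_*]$.

The variation $(\Gamma_1^\lambda)$ has velocity $XE_1-YE_2$ at $\lambda=1$, whose normal component is $N_3$. By (9), $N_3>0$ and $LN_3<0$ over $[0,\sigma_*[$. By symmetry, $N_3'(0)=0$.

Over functions of $\sigma$, $L$ is a positive multiple of an operator $u\mapsto(\rho u')'+\rho_0u$, where $\rho>0$. Let $f_0$ solve $Lf_0=0$ with $f_0(0)=1$ and $f_0'(0)=0$. The function $\rho(N_3'f_0-N_3f_0')$ vanishes at $0$ and strictly decreases over $[0,\sigma_*]$ for as long as $f_0>0$. At a first zero of $f_0$, it would be non-negative. Hence $f_0>0$ over $[0,\sigma_*]$.

The constant $\rho(f_0f'-f_0'f)$ is therefore negative at $\sigma_*$. Evaluating it at $0$ gives (iii). $\square$

## 8 - Lower Bounds for the Jacobian in $\mathrm{Sol}_3$.

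Let $(\Sigma_j)$ again be a sequence of models in $\mathrm{Sol}_3$. We exclude long necks by proving:

**Proposition 8.1**

*$J$ has a positive lower bound over $\Sigma_j$ independent of $j$.*

Over any $k$-surface, denote $u_1=u_{\partial_x}=e^zN_1$ and $u_2=u_{\partial_y}=e^{-z}N_2$. For any function $u$, let $W(u)$ be the determinant of the $1$-jets of $u_1$, $u_2$ and $u$ in an oriented orthonormal frame. Since $(\partial_x,\partial_y,V_0)$ everywhere spans unit volume, (4) gives:
$$W(u_{V_0})=J.\tag{11}$$
The map $W$ is a classical transformation of Darboux type:

**Lemma 8.2**

*Wherever $u_1du_2-u_2du_1\neq0$, there is a unique linear, second order operator $\hat L$, with the same principal part as $L$, such that $\hat LW(u)=0$ for every local solution of $Lu=0$. It varies continuously under smooth convergence of surfaces.*

**Proof:** Suppose, without loss of generality, that $u_1\neq0$, and choose analytic coordinates $(\xi,\eta)$ with $\eta=u_2/u_1$. The equation for $U=u/u_1$ is solved by $1$ and $\eta$, and so has the form:
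$$U_{\eta\eta}+b_1U_{\xi\xi}+b_2U_{\xi\eta}+b_3U_\xi=0.$$
Differentiating in $\xi$ gives a homogeneous equation for $U_\xi$ with the same principal part. Since $W(u)$ is a nowhere vanishing multiple of $U_\xi$, existence and continuity follow. By the Cauchy-Kovalevskaya Theorem, the $1$-jet of $U_\xi$ may be prescribed at any point, and uniqueness follows. $\square$

**Lemma 8.3**

*Let $Z$ be as in Section 7. Then $\hat L$ is defined over the whole of $Z$, and there exist $\mu>0$ and a smooth, positive, periodic function $v(\sigma)$ such that $\hat Lv=\mu v$.*

**Proof:** Denote $q=N_1N_2$. By Proposition 7.1 (ii), the form
$$u_1du_2-u_2du_1=-2q\,dz+N_1dN_2-N_2dN_1$$
never vanishes. By uniqueness, $\hat L$ is invariant under $\mathsf F$ and under the flow of $V_0$. Over functions of $\sigma$, it is thus a Sturm-Liouville operator which commutes with the reflections about $0$ and $\sigma_*$. Let $v>0$ be its principal Neumann eigenfunction over $[0,\sigma_*]$, extended by reflection, so that $\hat Lv=\mu v$. It remains to show that $\mu>0$.

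Let $f$ be as in Proposition 7.1 (iii). Up to sign, $W(f)$ equals:
$$\hat f=\frac{q'f-2qf'}{\sqrt{1+w^2}},$$
so that $\hat L\hat f=0$. The denominator is even about both end points. About $\sigma_*$, $q$ is even and $f$ is odd. About $0$, $q$ is odd, with $q'(0)>0$. Hence:
$$\hat f(\sigma_*)>0,\qquad\hat f'(\sigma_*)=0,\qquad\hat f'(0)=-\frac{q'(0)f'(0)}{\sqrt{1+w(0)^2}}>0.$$
The quotient $g=\hat f/v$ satisfies $(\rho_1g')'=-\mu\rho_2g$ for some positive functions $\rho_1$ and $\rho_2$, with $g(\sigma_*)>0$ and $g'(\sigma_*)=0$. If $\mu\leqslant0$, integrating backwards from $\sigma_*$ gives $g'\leqslant0$ over $[0,\sigma_*]$. This contradicts $g'(0)>0$. $\square$

**Proof of Proposition 8.1:** Let $J_j$ denote the Jacobian over $\Sigma_j$, let $p_j$ be a point where it is least, and suppose that $J_j(p_j)\to0$. Flow along $V_0$ until $p_j$ has height $0$. By Propositions 6.1 and 3.1, $(\Sigma_j,p_j)$ subconverges smoothly to a complete $k$-surface $(Z,p)$, over which $X$ and $Y$ are bounded and $XN_1,YN_2\geqslant0$.

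By Proposition 4.2, $Z$ is invariant under a non-zero field $a_0V_0+a_1\partial_x+a_2\partial_y$. Along its orbits, $\dot X=a_1e^z$, $\dot Y=a_2e^{-z}$ and $\dot z=a_0$. Boundedness forces $a_1=a_2=0$, so that $Z$ is as in Section 7.

Use $(\sigma,z)$ as coordinates on the universal cover of $Z$, with $p=(\sigma_0,0)$. Let $v$ be given by Lemma 8.3 and define:
$$\chi=1-\delta\big(z^2+(\sigma-\sigma_0)^2\big).$$
The coefficients of $\hat L$ are bounded, so that, over the disc $\{\chi\geqslant0\}$:
$$\hat L(v\chi)=\mu v\chi+O(\sqrt\delta).$$
Fix $\delta$ so small that this is positive wherever $v\chi\geqslant\min v$.

For large $j$, this disc also parametrises a portion of $\Sigma_j$, with $p$ corresponding to $p_j$, and the operators $\hat L_j$ converge to $\hat L$. Let $q_j$ maximise $v\chi/J_j$ over the disc. Since $J_j(q_j)\geqslant J_j(p_j)$:
$$(v\chi)(q_j)\geqslant v(p)\geqslant\min v.$$
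In particular, $q_j$ is an interior point and, for large $j$, $\hat L_j(v\chi)(q_j)>0$.

However, a multiple of $J_j$ touches $v\chi$ from above at $q_j$, and $\hat L_jJ_j=0$ by (11). Hence $\hat L_j(v\chi)(q_j)\leqslant0$, which is absurd. $\square$

## 9 - Existence and Uniqueness.

Let $M$ be either of the groups under consideration.

**Lemma 9.1**

*For every $k>0$, $M$ contains a model of curvature $k$.*

**Proof:** Let $I\subseteq\,]0,\infty[$ be the set of curvatures of models.

*$I$ is open.* Over a model, $L$ maps $\mathsf F$-invariant $C^{2,\alpha}$ functions to $\mathsf F$-invariant $C^{0,\alpha}$ functions. This map is Fredholm of index $0$, since $L-t$ is an equivariant isomorphism for large $t$. By Proposition 4.1 (ii), any element of its kernel is $u_V$ for some $\mathsf F$-invariant $V$, and is thus zero. The Implicit Function Theorem yields equivariant spheres of every nearby curvature. These still satisfy $J>0$ and bound convex balls.

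*$I$ is non-empty.* In exponential coordinates about $e$, $\mathsf F$ acts linearly, and the rescaled metrics converge smoothly to the Euclidean metric. Over the Euclidean unit sphere, the kernel of $L=\Delta+2$ consists of the linear functions, of which only $0$ is invariant. The same argument thus produces models for all large $k$.

*$I$ is closed.* Let $(\Sigma_j)$ be models with $k_j\to k\in\,]0,\infty[$. By Proposition 5.1, or by Propositions 6.1 and 8.1, the sequence is non-collapsing and $J$ is bounded below. By Proposition 3.1, the parametrisations by $G^{-1}$ then have uniformly bounded derivatives of every order. They take values in a fixed compact set, since, in $\mathrm{Sol}_3$, $\Sigma_j$ has bounded diameter and contains both of the points $(0,0,\pm\ell)$.

A subsequence therefore converges smoothly to an equivariant $k$-sphere with $J>0$. For large $j$, this limit is a small normal graph over $\Sigma_j$. Since $\Sigma_j$ has a uniform collar in $B_j$, and $B_j$ may be extended by a uniform exterior collar, the limit also bounds a convex ball.

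It follows that $I=\,]0,\infty[$. $\square$

**Proof of Theorem 1.1:** Let $S_k$ be a model of curvature $k$. By Lemma 6.2, it is embedded, and every closed $k$-surface is a sphere. Proposition 4.1 (i) completes the proof. $\square$

**Proof of Theorem 1.2:** By Lemma 9.1 and Proposition 4.1 (i), it only remains to show that a closed, embedded $k$-surface is a sphere. Such a surface separates $S^3$, and one side of it is a convex domain $B$. The universal cover of $B$ is again a convex domain, and is compact by Lemma 5.2. Thus $\pi_1(B)$ is finite. By Alexander duality, the genus of $\partial B$ equals the first Betti number of $B$, and is therefore zero. $\square$

## 10 - Bibliography.

[1] Abresch U., Rosenberg H., A Hopf differential for constant mean curvature surfaces in $\mathbb S^2\times\mathbb R$ and $\mathbb H^2\times\mathbb R$, *Acta Math.* **193** (2004), 141–174

[2] Cheeger J., Gromoll D., On the structure of complete manifolds of nonnegative curvature, *Ann. of Math.* **96** (1972), 413–443

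[3] Daniel B., Mira P., Existence and uniqueness of constant mean curvature spheres in $\mathrm{Sol}_3$, *J. Reine Angew. Math.* **685** (2013), 1–32

[4] Espinar J. M., Gálvez J. A., Rosenberg H., Complete surfaces with positive extrinsic curvature in product spaces, *Comment. Math. Helv.* **84** (2009), 351–386

[5] Gálvez J. A., Mira P., Uniqueness of immersed spheres in three-manifolds, *J. Differential Geom.* **116** (2020), 459–480

[6] Gálvez J. A., Mira P., Rotational symmetry of Weingarten spheres in homogeneous three-manifolds, *J. Reine Angew. Math.* **773** (2021), 21–66

[7] Gilbarg D., Trudinger N. S., *Elliptic Partial Differential Equations of Second Order*, Springer, Berlin, (2001)

[8] Labourie F., Problèmes de Monge-Ampère, courbes holomorphes et laminations, *Geom. Funct. Anal.* **7** (1997), 496–534

[9] Liebmann H., Eine neue Eigenschaft der Kugel, *Nachr. Ges. Wiss. Göttingen* (1899), 44–55

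[10] Meeks W. H. III, Constant mean curvature spheres in $\mathrm{Sol}_3$, *Amer. J. Math.* **135** (2013), 763–775

[11] Meeks W. H. III, Mira P., Pérez J., Ros A., Constant mean curvature spheres in homogeneous three-manifolds, *Invent. Math.* **224** (2021), 147–244

[12] Meeks W. H. III, Mira P., Pérez J., Ros A., Constant mean curvature spheres in homogeneous three-spheres, *J. Differential Geom.* **120** (2022), 307–343

[13] Milnor J., Curvatures of left invariant metrics on Lie groups, *Adv. Math.* **21** (1976), 293–329

[14] Qiu G., Interior Hessian estimates for $\sigma_2$ equations in dimension three, *Front. Math.* **19** (2024)

[15] Shankar R., Yuan Y., Hessian estimates for the sigma-2 equation in dimension four, *Ann. of Math.* **201** (2025)

[16] Smith G., Compactness results for immersions of prescribed Gaussian curvature I - analytic aspects, *Adv. Math.* **229** (2012)
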